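# Existence and non-existence of minimizers for the smallest Dirac eigenvalue in a spin-conformal class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ammann proved that the infimum of $\lambda_1^+\operatorname{vol}^{1/n}$ over a spin-conformal class is attained if it is smaller than its value on the round sphere. It has been open whether this hypothesis holds for every class other than the round one. We show that it does not: in each dimension $n\ge2$ there are other classes where the two values agree and no minimizer exists. For $n\ge6$ this happens on an open set of nowhere conformally flat metrics. We also give a pointwise condition on the Weyl tensor under which a minimizer does exist. Finally, on every closed spin manifold of dimension at least $3$, the supremum of these infima is the spherical value.

**Mathematics Classification:** 58J50, 53C27 (Primary), 35B33, 30F40 (Secondary)

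## 1. Introduction

Let $(M,g,\sigma)$ be a closed connected Riemannian spin manifold of dimension $n\ge2$, and let $\lambda_1^+(g)$ be the smallest positive eigenvalue of its Dirac operator $D$. We study
$$\lambda^+_{\min}(M,[g],\sigma)=\inf_{\tilde g\in[g]}\lambda_1^+(\tilde g)\operatorname{vol}(M,\tilde g)^{1/n}.$$
By [14, 3, 6] one has $0<\lambda^+_{\min}\le\Lambda_n$. Here $\Lambda_n=\frac n2\omega_n^{1/n}$ is the value on the round sphere, and $\omega_n=\operatorname{vol}(S^n)$. The main theorem of Ammann's article [4] assumes
$$\lambda^+_{\min}(M,[g],\sigma)<\Lambda_n. \tag{1.1}$$
It provides a solution of $D\varphi=\lambda^+_{\min}|\varphi|^{2/(n-1)}\varphi$ such that $|\varphi|^{4/(n-1)}g$ attains the infimum in the enlarged class $\overline{[g]}=\{u^2g: u\in L^\infty,\ u\ge0\}$.

In the Yamabe problem, Aubin and Schoen showed that the analogue of (1.1) fails only for the round sphere. Whether the same is true here is posed as an open problem in [17], and is recorded as still open in [18].

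Inequality (1.1) is known for conformally flat manifolds with invertible $D$ whose mass endomorphism has a positive eigenvalue [7], and for certain metrics on spheres [13, 18]. It was asserted for all manifolds that are not conformally flat, for $n\ge7$ in a preprint quoted in [4] and for $n\ge6$ in [17]. Wei and Xu [18] recently pointed out a gap in the latter proof and left the assertion undecided. Martynyuk [16] extended Ammann's theorem on surfaces to higher eigenvalues, again assuming a strict inequality.

We answer the open problem negatively in every dimension, disprove the two assertions, and prove a corrected version of them. Let $W$ be the Weyl tensor. In an orthonormal basis put $W_{ij}=\frac14\sum_{k,l}W_{ijkl}\,e_k\wedge e_l$ and $|W|^2=\sum W_{ijkl}^2$. For a unit spinor $\Phi$ define
$$\mathcal W(\Phi)=12\sum_{i,j}|W_{ij}\cdot\Phi|^2-|W|^2=\tfrac12|W|^2-12\sum_{i,j}\langle (W_{ij}\wedge W_{ij})\cdot\Phi,\Phi\rangle. \tag{1.2}$$

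**Theorem 1.1.**

**(A)** *Let $n\ge2$ and $k\ge1$. The connected sum of $k$ copies of $S^{n-1}\times S^1$ carries a conformally flat metric $g$ and a spin structure such that $\lambda^+_{\min}=\Lambda_n$ and the infimum is not attained in $\overline{[g]}$. For $k=1$ one may take the Riemannian product with any sufficiently long circle, with spinors antiperiodic along that circle.*

**(B)** *Let $n\ge6$. Write the points of $S^n$ as $(y,z)\in\mathbb R^3\times\mathbb R^{n-2}$, and put $h=|y|^2|dy|^2-\langle y,dy\rangle^2$. There is $\delta>0$ with the following property. Every smooth metric*
$$g=g_{\rm can}+th',\qquad 0<t<\delta,\quad \|h'-h\|_{C^3}<\delta,$$
*has nowhere vanishing Weyl tensor and satisfies $\lambda^+_{\min}=\Lambda_n$, and the infimum is not attained in $\overline{[g]}$.*

**(C)** *Let $n\ge4$, and suppose that $\mathcal W(\Phi)<0$ for some unit spinor at some point of $M$. If $n\in\{4,5\}$, suppose also that $\ker D=0$. Then (1.1) holds, and the infimum is attained in $\overline{[g]}$.*

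Part (A) includes surfaces of every positive genus. By (B), the metrics on $S^n$ that admit a minimizer are not $C^\infty$-dense in any neighbourhood of the round metric when $n\ge6$.

Part (C) applies to every non-flat manifold of dimension $n\ge6$ with a parallel spinor, since then $W_{ij}\cdot\Phi=0$ and $W\not\equiv0$. In dimension $4$ its curvature condition says that one of $|W^+|^2$, $|W^-|^2$ is somewhere more than twice the other. A Clifford $4$-form term as in (1.2) appears in [17, 18]. In [18] both signs of the resulting energy correction are realized by special metrics on $S^n$, $n\ge20$. The main task in (A) and (B) is to control *all* solutions, rather than to construct some.

Our second result shows that, for $n\ge3$, the topology of $M$ never forces a uniform gap in (1.1).

**Theorem 1.2.** *Let $n\ge3$, and let $\mathcal R$ be the set of metrics on $(M,\sigma)$ for which $\dim\ker D$ is smallest. Then $\sup_{g\in\mathcal R}\lambda^+_{\min}(M,[g],\sigma)=\Lambda_n$.*

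In particular, for $n\ge3$ the spinorial $\tau$-invariant studied in [5] equals $\Lambda_n$ whenever some metric has invertible Dirac operator. We do not decide whether this supremum is attained on every manifold, or whether (B) has analogues for $n=3,4,5$.

The article is organized as follows. Section 2 recalls the variational problem, and Section 3 treats the sphere. Sections 4 and 5 compute the energy of approximate solutions, and Section 6 compares them with true solutions. Theorem 1.1 is proved in Section 7 and Theorem 1.2 in Section 8. The appendix lists some analytical tools.

**Remark.** Reversing the sign of Clifford multiplication gives the same results for the first negative eigenvalue.

## 2. The variational principle

Put $p=\frac{2n}{n-1}$, $q=\frac{2n}{n+1}$ and $(\psi,\varphi)=\operatorname{Re}\int\langle\psi,\varphi\rangle$. We write $H_1^s$ for the spinors with one derivative in $L^s$.

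When $g$ is replaced by $u^2g$, we identify spinors so that $|\varphi|$ is multiplied by $u^{-(n-1)/2}$. Then $|D\varphi|$ is multiplied by $u^{-(n+1)/2}$. The quantities $\|\varphi\|_p$, $\|D\varphi\|_q$ and $(D\varphi,\chi)$ are conformally invariant, and so is the equation
$$D\varphi=f(\varphi):=\tfrac n2|\varphi|^{p-2}\varphi,\qquad\varphi\in H_1^q. \tag{2.1}$$
Its solutions are the critical points of
$$J(\varphi)=\tfrac12(D\varphi,\varphi)-\tfrac{n-1}4\|\varphi\|_p^p,$$
and they satisfy $J(\varphi)=\frac14\|\varphi\|_p^p$. We call a solution *small* if $0<\|\varphi\|_p^p\le\omega_n$. By [4, §2],
$$\frac1{\lambda^+_{\min}}=\sup_{D\varphi\ne0}\mathcal F(\varphi),\qquad \mathcal F(\varphi)=\frac{(D\varphi,\varphi)}{\|D\varphi\|_q^2}. \tag{2.2}$$

**Lemma 2.1.** *If there is no small solution, then $\lambda^+_{\min}=\Lambda_n$ and the infimum is not attained in $\overline{[g]}$.*

**Proof.** Suppose that $u^2g$ is a minimizer. By [4, §3] there is a spinor $\varphi$ with
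$$(D\varphi,\varphi)=\lambda_1^+(u^2g)^{-1}\int u^{-1}|D\varphi|^2>0.$$
Hölder's inequality gives $\|D\varphi\|_q^2\le\|u\|_n\int u^{-1}|D\varphi|^2$, so $\varphi$ maximizes $\mathcal F$. By the Euler–Lagrange equation [4, §2], a multiple of $\varphi$ plus a harmonic spinor solves (2.1), and the $p$-th power of its $L^p$-norm is $(\frac2n\lambda^+_{\min})^n\le\omega_n$. This is excluded. So there is no minimizer, and by Ammann's theorem (1.1) fails. ∎

## 3. The round sphere

Regard $S^n=\mathbb R^n\cup\{\infty\}$ as the boundary of hyperbolic space
$$\mathbb H^{n+1}=\{b=(a,\varepsilon):a\in\mathbb R^n,\ \varepsilon>0\},$$
with distance $d$ and base point $o=(0,1)$. Write $|x-b|^2=|x-a|^2+\varepsilon^2$. For a constant unit spinor $\Phi$ put
$$P_b=\frac{2\varepsilon}{|x-b|^2},\qquad g_b=P_b^2g_{\rm eucl},\qquad \beta_{b,\Phi}=(2\varepsilon)^{\frac{n-1}2}\,\frac{(\varepsilon-(x-a))\cdot\Phi}{|x-b|^n}.$$
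We call $\beta_{b,\Phi}$ a *bubble* with centre $b$. These are the unit Killing spinors, with constant $-\frac12$, of the round metrics $g_b$. They solve (2.1), and $|\beta_{b,\Phi}|^pdx=d\mathrm{vol}_{g_b}$.

The bubbles form a manifold $\mathcal B$ of dimension $n+2N$, where $N=2^{[n/2]}$. The group $\mathcal G=\mathrm{Spin}_0(n+1,1)$ acts on $\mathbb H^{n+1}$, on $S^n$ and on spinors, and it preserves $\mathcal B$. We use the following known classification.

**Theorem 3.1** ([4, §4]; for weak solutions [9]). *Every small solution on $S^n$, $n\ge2$, is a bubble.*

The next lemma is due to Isobe [12]. We include a short proof.

**Lemma 3.2.** *For $\beta\in\mathcal B$, the space of solutions of $Dz=f'(\beta)z$ is $T_\beta\mathcal B$.*

**Proof.** Work in the metric $g_b$, where $b$ is the centre of $\beta$. With $u=\operatorname{Re}\langle z,\beta\rangle$, the equation reads $(D-\frac n2)z=\frac n{n-1}u\beta$.

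The metric connection $\tilde\nabla_X=\nabla_X+\frac12X\cdot$ makes $\beta$ parallel. The Schrödinger–Lichnerowicz formula gives $\tilde\nabla^*\tilde\nabla=(D+\frac n2-1)(D-\frac n2)$. Therefore
$$d^*du=\operatorname{Re}\langle\tilde\nabla^*\tilde\nabla z,\beta\rangle=nu,$$
so $u$ lies in a space of dimension $n+1$. If $u=0$, then $z$ is a Killing spinor that is real-orthogonal to $\beta$, and these form a space of dimension $2N-1$. Thus the solution space has dimension at most $n+2N$. It contains $T_\beta\mathcal B$. ∎

**Lemma 3.3.** *There is a function $\kappa$ with $ce^{-nd/2}\le\kappa(d)\le Ce^{-nd/2}$, $c>0$, such that for $b=(a,\varepsilon)$ and $b'=(a',\varepsilon')$*
$$(D\beta_{b,\Phi},\beta_{b',\Phi})=\frac{\varepsilon+\varepsilon'}{\sqrt{\varepsilon\varepsilon'}}\;\kappa(d(b,b')).$$

**Proof.** We omit positive factors depending only on $n$. With $A=|x-b|^2$ and $A'=|x-b'|^2$, the left side is
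$$\varepsilon^{\frac{n+1}2}\varepsilon'^{\frac{n-1}2}\int\frac{\varepsilon\varepsilon'+\langle x-a,x-a'\rangle}{A^{n/2+1}A'^{n/2}}\,dx .$$
Use Feynman's formula
$$A^{-n/2-1}A'^{-n/2}=\int_0^1s^{n/2}(1-s)^{n/2-1}\big(sA+(1-s)A'\big)^{-n-1}ds.$$
Here $sA+(1-s)A'=|y|^2+\Delta$, where
$$y=x-sa-(1-s)a',\qquad \Delta=s\varepsilon^2+(1-s)\varepsilon'^2+s(1-s)|a-a'|^2.$$
Up to a term odd in $y$, the numerator is $\varepsilon\varepsilon'+|y|^2-s(1-s)|a-a'|^2$. Inversion in the sphere $|y|^2=\Delta$ shows that $\int(|y|^2-\Delta)(|y|^2+\Delta)^{-n-1}dy=0$. Hence the $y$-integral equals
$$(\varepsilon+\varepsilon')\big(s\varepsilon+(1-s)\varepsilon'\big)\Delta^{-n/2-1}.$$
The substitution $\tau=s\varepsilon/((1-s)\varepsilon')$ now gives the formula, with
$$\kappa(d)=\int_0^\infty\frac{\tau^{n/2}(1+\tau)\,d\tau}{\big((\tau+e^d)(\tau+e^{-d})\big)^{n/2+1}}.$$
The integral over $\tau\ge1$ is comparable to $e^{-nd/2}$. The rest is $O((1+d)e^{-(n/2+1)d})$. ∎

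## 4. Perturbations of the metric

Let $B$ be a positive symmetric endomorphism field on $(M,g)$, and put $g^B=g(B^{-1}\cdot,B^{-1}\cdot)$. Following Bourguignon and Gauduchon [10], we identify the spinor bundles through the frames $(e_i)$ and $(Be_i)$. Then
$$(\det B)^{-1/2}D_{g^B}(\det B)^{1/2}=\sum_ie_i\cdot\nabla_{Be_i}+\tfrac12\operatorname{div}B+Z=:D+Q, \tag{4.1}$$
$$Z=\tfrac14\sum_{i,j,k}\langle B^{-1}(\nabla_{Be_i}B)e_j,e_k\rangle\,e_i\wedge e_j\wedge e_k .$$
Indeed, the term of order zero is the sum of a vector and a $3$-form. At a point where $\nabla e_i=0$, the $3$-form is $\frac18\sum g^B([Be_i,Be_j],Be_k)\,e_i\wedge e_j\wedge e_k=Z$. The vector is determined by the symmetry of the operator on $L^2(g)$.

Until Section 8 we take $B=e^H$ with $\operatorname{tr}H=0$. Every conformal class has a representative of this form. For bounded $H$ we have $Z=Z_2(H)+O(|H|^2|\nabla H|)$, where
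$$Z_2(H)=-\tfrac14\sum H_{km}\nabla_iH_{mj}\;e_i\wedge e_j\wedge e_k .$$

Let $g$ be flat or round. A bubble is a positive function times a twistor spinor, so $\nabla_X\beta=X(u)\beta+X\cdot\zeta$ for a real function $u$ and a spinor $\zeta$. Equation (2.1) gives $\operatorname{Re}\langle\zeta,\beta\rangle=-\frac12|\beta|^p$. It follows that, pointwise,
$$\operatorname{Re}\langle Q\beta,\beta\rangle=\tfrac12\operatorname{tr}(e^H-1)\,|\beta|^p+\langle Z\beta,\beta\rangle. \tag{4.2}$$
This expression has no term linear in $H$. In the flat metric, for $b=(0,\varepsilon)$ and any $3$-form $Z$,
$$\langle Z\beta_{b,\Phi},\beta_{b,\Phi}\rangle=\frac{P_b^n}{2\varepsilon}\,\big\langle(\varepsilon^2Z+2\varepsilon\,x\wedge Z-x\cdot Z\cdot x)\Phi,\Phi\big\rangle. \tag{4.3}$$

**Adapted charts.** Given a point of a Riemannian manifold, make the Ricci tensor vanish there by a conformal change. Take normal coordinates, and divide the metric by $(\det g)^{1/n}=1+O(|x|^3)$. On a ball $U$ the metric is then $e^{-2H}$ with $\operatorname{tr}H=0$, and
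$$|H-H^W|+|x|\,|\nabla(H-H^W)|\le Ct|x|^3,\qquad|W|\le Ct,\qquad H^W_{jk}=\tfrac16\sum W_{jakb}x_ax_b. \tag{4.4}$$
Here $t=1$, and $W$ is the Weyl tensor at $0$.

Only the $3$-jet of the change of coordinates matters, and it can be chosen to depend smoothly on the $2$-jet of the metric. So if a metric is $O(t)$-close in $C^3$ to the Euclidean one, (4.4) can be achieved with this small $t$. The diffeomorphism used fixes $0$, has compact support, and is $O(t)$-close to the identity in $C^4$.

Since $H^Wx=0$, $\operatorname{tr}H^W=0$ and $\operatorname{div}H^W=0$, all radial functions $u_1,u_2$ satisfy
$$\Big(\sum e_i\cdot\nabla_{H^We_i}+\tfrac12\operatorname{div}H^W\Big)(u_1+u_2x)\cdot\Phi=0. \tag{4.5}$$

**Lemma 4.1.** *The mean of $\frac14|H^W|^2+\langle (x\wedge Z_2(H^W))\Phi,\Phi\rangle$ over $|x|=1$ is $\mathcal W(\Phi)/(48n(n+2))$.*

**Proof.** We sum over repeated indices and multiply all means by $n(n+2)$. The mean of $x_ax_bx_cx_d$ is then $\delta_{ab}\delta_{cd}+\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc}$. The first summand gives
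$$\tfrac1{144}\big(|W|^2+W_{jakb}W_{jbka}\big)=\tfrac1{96}|W|^2.$$
By the Bianchi identity, the part of $W_{mijc}$ that is skew in $i,j$ is $-\frac12W_{mcij}$. So the skew part of $\partial_iH^W_{mj}$ is $-\frac14W_{mcij}x_c$, and
$$x\wedge Z_2=\tfrac1{96}W_{kamb}W_{mcij}\,x_ax_bx_cx_d\;e_d\wedge e_i\wedge e_j\wedge e_k .$$
By the same identity, the mean of this form is
$$\tfrac1{96}\cdot\tfrac32W_{kdmc}W_{mcij}\,e_d\wedge e_i\wedge e_j\wedge e_k=-\tfrac14W_{mc}\wedge W_{mc}.$$
Now compare with (1.2). ∎

**Lemma 4.2.** *Let $n\ge6$, and assume (4.4) with $0<t\le1$. Let $\eta$ be a fixed bounded function equal to $1$ near $0$, and let $\beta=\beta_{(a,\varepsilon),\Phi}$. As $\varepsilon\to0$ and $a/\varepsilon\to0$, we have, uniformly in $t$, $H$ and $\Phi$,*
$$\|Q\beta\|_{L^q(U)}=o(t\varepsilon^2),\qquad\int_U\eta^2\operatorname{Re}\langle Q\beta,\beta\rangle=c_n\varepsilon^4\mathcal W(\Phi)+o(t^2\varepsilon^4),\qquad c_n>0 .$$

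**Proof.** It suffices to treat sequences along which $\Phi$ converges and $W/t\to W'$. Rescale by $x=\varepsilon y$. Then $t^{-1}\varepsilon^{-2}H\to H^{W'}$ and $\beta\to\beta_{o,\Phi}$ in $C^1_{\rm loc}$. By (4.1) and (4.2), the rescaled quantities satisfy
$$t^{-1}\varepsilon^{-2}|Q\beta|\le C(1+|y|)^{2-n},\qquad t^{-2}\varepsilon^{-4}|\operatorname{Re}\langle Q\beta,\beta\rangle|\le C(1+|y|)^{5-2n}.$$
For $n\ge6$ these bounds lie in $L^q$ and $L^1$ respectively, so dominated convergence applies.

The first quantity tends to $0$ by (4.5). The limit of $t^{-2}\varepsilon^{-4}\operatorname{Re}\langle Q\beta,\beta\rangle$ is $\frac14|H^{W'}|^2P_o^n+\langle Z_2(H^{W'})\beta,\beta\rangle$. As $Z_2(H^{W'})$ is odd in $y$, only the middle term of (4.3) contributes to the integral. Lemma 4.1 finishes the proof. ∎

## 5. Schottky manifolds

The subgroup $\mathrm{SL}(2,\mathbb R)=\mathrm{Spin}_0(2,1)$ of $\mathcal G$ preserves a plane $\mathbb H^2\ni o$, and $-1$ acts on spinors as $-1$. A hyperbolic element $\gamma$ of translation length $\ell_\gamma$ has $|\operatorname{tr}\gamma|=2\cosh(\ell_\gamma/2)$. After conjugation in $\mathcal G$ it acts by
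$$\beta_{b,\Phi}\mapsto\operatorname{sgn}(\operatorname{tr}\gamma)\,\beta_{Tb,\Phi},\qquad T=e^{\ell_\gamma}.$$
Hence Lemma 3.3 gives, for every bubble $\beta$ with centre $b$,
$$(D\beta,\gamma\beta)=\operatorname{tr}(\gamma)\,\kappa(d(b,\gamma b)). \tag{5.1}$$
The sign does not depend on the bubble. This is the reason for Theorem 1.1(A). For one generator, the two signs correspond to the two kinds of Delaunay-type solutions in [15].

Fix $k$ distinct geodesics of $\mathbb H^2$ through $o$. Let $\gamma_i$ be the translation by $\ell$ along the $i$-th geodesic, lifted with **negative trace**. Let $\Gamma=\Gamma_\ell$ be the group they generate. In this section $\ell$ is large, and constants are independent of $\ell$ and $b$.

For $\alpha\in\{\gamma_i^{\pm1}\}$, the set $\{P_{\alpha o}>P_o\}$ is a cap around the attracting fixed point of $\alpha$, with $g_o$-radius comparable to $e^{-\ell/2}$. These $2k$ caps have disjoint closures. Thus $\Gamma$ is free and acts as a classical Schottky group.

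Its domain of discontinuity $\Omega$ has full measure, and $M_\ell=\Omega/\Gamma$ is the connected sum of $k$ copies of $S^{n-1}\times S^1$. The inclusion $\Gamma\subset\mathcal G$ defines a spin structure on $M_\ell$, whose spinors are the $\Gamma$-invariant spinors on $\Omega$.

For $b\in\mathbb H^{n+1}$ put $r_\gamma=e^{-d(b,\gamma b)/2}$ and $r=r(b)=\max_{\gamma\ne1}r_\gamma$. We write $\sum'$ for sums over $\Gamma\setminus\{1\}$.

**Lemma 5.1.** *For all $b$ we have $r\le Ce^{-\ell/2}$ and*
$$\sum{}'\,r_\gamma^{1/2}\le Cr^{1/2},\qquad\sum{}'\,\ell_\gamma^{1/2}r_\gamma\le C\ell^{1/2}r,\qquad\sum{}'\operatorname{tr}(\gamma)\,\kappa(d(b,\gamma b))\le-c\,e^{\ell/2}r^n .$$

**Proof.** Let $\gamma=\alpha_1\cdots\alpha_m$ be a reduced word. The polygon $o,\alpha_1o,\dots,\gamma o$ has sides of length $\ell$ and angles bounded below. By the standard estimate for broken geodesics in hyperbolic space, it is at Hausdorff distance at most $C$ from $[o,\gamma o]$, and
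$$d(o,\gamma o)\ge m(\ell-C). \tag{5.2}$$
Taking powers gives $\ell_\gamma\ge m(\ell-C)$ for cyclically reduced words. In general $\ell-C\le\ell_\gamma\le m\ell$.

Since triangles are thin, the closed convex hull of $\Gamma o$ in $\mathbb H^2$ lies within distance $C$ of the tree $\Gamma\cdot\bigcup_i[o,\gamma_io]$. Let $b_0$ be the point of the hull nearest to $b$, and put $s=d(b,b_0)$. The polygon $b,b_0,\gamma b_0,\gamma b$ has angles at least $\pi/2$ and a long middle side. Hence
$$d(b,\gamma b)=2s+d(b_1,\gamma b_1)+O(1)\qquad(\gamma\neq1),$$
where $b_1$ is a point of the tree near $b_0$.

The assertions do not change when $b$ is moved by $\Gamma$. So we may assume that $b_1\in[o,\alpha o]$ for a letter $\alpha$, and that $d(o,b_1)\le\ell/2$.

For $m=1$ we have $d(b_1,\gamma b_1)\ge\ell$, with equality for $\gamma=\alpha$. For $m\ge2$ we have $d(b_1,\gamma b_1)\ge\ell+m\ell/4$. This follows from $\ell_\gamma\ge2(\ell-C)$ if $m=2$, and from (5.2) if $m\ge3$. Consequently $r$ and $r_\alpha$ are comparable to $e^{-s-\ell/2}$, and for $m\ge2$
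$$r_\gamma\le Cre^{-m\ell/8},\qquad|\operatorname{tr}\gamma|\,r_\gamma\le Ce^{-s}\le Ce^{\ell/2}r .$$
There are at most $(2k)^m$ words of length $m$, so the first three assertions follow.

In the last sum all terms with $m=1$ are negative, and the term of $\alpha$ is at most $-ce^{\ell/2}r^n$. The remaining terms add up to at most
$$Ce^{\ell/2}r^n\sum_{m\ge2}(2k)^me^{-m\ell/8}=o(e^{\ell/2}r^n).\qquad∎$$

We now use the metric $g_b$ and its chordal distance. Put $u_\gamma=P_{\gamma b}/P_b$. Up to null sets,
$$F=F_b=\{x\in\Omega:u_\gamma(x)\le1\text{ for all }\gamma\}$$
is a fundamental domain, and $\gamma F\subset\{u_\gamma\ge1\}$.

Let $x_\gamma$ be the endpoint of the ray from $b$ through $\gamma b$. Then $u_\gamma(x)^{-1}=\cosh d-\sinh d\cos\theta$, where $d=d(b,\gamma b)$ and $\theta$ is the angle between $x$ and $x_\gamma$. Therefore
$$u_\gamma(x)\le4r_\gamma^2|x-x_\gamma|^{-2},\qquad\operatorname{vol}(\gamma F)\le Cr_\gamma^n. \tag{5.3}$$

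**Proposition 5.2.** *Let $\beta$ be a bubble with centre $b$. The Poincaré series $\Theta=\sum_{\gamma\in\Gamma}\gamma\beta$ is a spinor on $M_\ell$. It satisfies*
$$\|\Theta-\beta\|_{L^1(S^n,g_b)}\le Cr^{n-1},\qquad\|\Theta\|_p^p=\omega_n+O(r^{1/2}),\qquad\|D\Theta-f(\Theta)\|_q\le Cr^{n/2},$$
*and*
$$J(\Theta)\ge\tfrac14\omega_n+c\,e^{\ell/2}r^n .$$

**Proof.** By Lemma 5.1 the series converges in $C^1_{\rm loc}(\Omega)$. Put $R=\Theta-\beta$, so that $|R|\le w:=\sum'u_\gamma^{(n-1)/2}$.

We estimate $w$ term by term. We use (5.3), the bound $u_\gamma\le1$ on $F$, and the inequality $\int_E|x-x_\gamma|^{1-n}\le C\operatorname{vol}(E)^{1/n}$. With Lemma 5.1 this gives
$$\int_{S^n}w\le Cr^{n-1},\qquad\int_{S^n\setminus F}(1+w)\le Cr^n,\qquad\int_Fw^p\le Cr^n,\qquad\|w\|_{L^q(F)}\le Cr^{n/2}.$$
If $n\ge3$, it also gives $\int_Fw^2\le Cr^n$. Since $D\Theta=\frac n2\sum u_\gamma\,\gamma\beta$, we have $|D\Theta-f(\Theta)|\le C(w+w^{p-1})$ on $F$. The first three assertions follow.

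Put $I=\sum'(D\beta,\gamma\beta)=\frac n2\int_{S^n}\operatorname{Re}\langle\beta,R\rangle$. Unfolding the integral over $F$ gives $(D\Theta,\Theta)=\frac n2\omega_n+I$. Taylor's formula gives
$$\tfrac{n-1}4\int_F|\beta+R|^p=\tfrac{n-1}4\omega_n+I+O\Big(r^n+\int_F|R|^2\Big).$$
Therefore
$$J(\Theta)=\tfrac14\omega_n-\tfrac12I+O\Big(r^n+\int_F|R|^2\Big).$$
By (5.1) and Lemma 5.1, $I\le-ce^{\ell/2}r^n$. This completes the proof for $n\ge3$.

For $n=2$ we show that
$$\int_F|\gamma\beta+\gamma^{-1}\beta|^2\le C\ell_\gamma r_\gamma^2. \tag{5.4}$$
By Lemma 5.1 this implies $\int_F|R|^2\le C\ell r^2$, which suffices.

Choose Euclidean coordinates in which $\gamma$ is the dilation by $T=e^{\ell_\gamma}$ and $b=(a,\varepsilon)$ has $|b|=1$. Then $r_\gamma^2\ge c\varepsilon^2/T$, and the integrand becomes $|\beta_{Tb,\Phi}+\beta_{b/T,\Phi}|^2P_b\,dx$.

Write $\beta_{b,\Phi}=\sqrt{2\varepsilon}\,K(x-b)\Phi$, where $K$ is odd and homogeneous of degree $-1$ on $\mathbb R^3$. The function
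$$X\mapsto T^{1/2}K(X-Tb)+T^{-1/2}K(X-b/T)$$
vanishes at $X=b$, and its gradient is $O(T^{-1/2})$ on $|X-b|\le\frac12$. So the region $|x-b|\le\frac12$ contributes $O(\varepsilon^2/T)$.

Elsewhere we bound the integrand by $2(P_{Tb}+P_{b/T})P_b$. The integral of $P_{b/T}P_b$ over $\{P_{b/T}\le P_b,\ |x-b|\ge\frac13\}$ is at most
$$C\varepsilon^2\int_{\mathbb R^2}\min\{1,\,T^{-1}|x-a/T|^{-2}\}\,(1+|x|)^{-2}dx\le C\varepsilon^2T^{-1}\log T .$$
Inversion in the unit sphere fixes $b$, exchanges $Tb$ and $b/T$, and maps $\{|x-b|\ge\frac12\}$ into $\{|x-b|\ge\frac13\}$. So the term $P_{Tb}P_b$ obeys the same bound, and (5.4) follows. ∎

The next lemma also holds for the trivial group, with $F=S^n$ and $r=0$. Put $\|Dv\|_*=\sup_b\|Dv\|_{L^1(S^n,g_b)}$.

**Lemma 5.3.** *Let $v\in H_1^q(M_\ell)$.*

(a) *In the metric $g_b$, we have $\int_{S^n\setminus F}|v|\le Cr^{1/2}\|v\|_p$ and $\int_{S^n\setminus F}|Dv|\le Cr^{1/2}\|Dv\|_q$. The integrable spinor $Dv$ is the image of $v$ under $D$ in the sense of distributions on all of $S^n$.*

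(b) *As $\ell\to\infty$,*
$$\|v\|_p\le C\|Dv\|_*^{\frac2{n+1}}\|Dv\|_q^{\frac{n-1}{n+1}}+o(1)\|Dv\|_q\le C'\|Dv\|_q .$$

**Proof.** (a) The estimates follow from Hölder's inequality on each $\gamma F$, together with (5.3) and Lemma 5.1. Next write $v=\sum\gamma(\chi v)$, where the translates of $\chi\in C_c^\infty(\Omega)$ form a partition of unity. By the same estimates, this series and the series $\sum D\gamma(\chi v)$ converge in $L^1(S^n)$.

(b) Take $b=o$. By (a), the Green function of the sphere gives
$$|v(x)|\le C\int_{S^n}|x-y|^{1-n}|Dv(y)|\,dy.$$
We apply (T3) of the appendix to the restriction of $Dv$ to the $2k+1$ sets $\gamma F$ with word length at most $1$. The constant $K$ in (T3) is at most $C\|Dv\|_*$, because for each ball of radius $\varrho$ there is a $b'$ with $P_{b'}/P_o\ge c/\varrho$ on it.

If $\gamma$ has word length at least $2$, then $\gamma F$ lies within $Ce^{-\ell}$ of the centre of one of the $2k$ caps. Its distance from $F$ is therefore at least $ce^{-\ell/2}$. Its contribution to $\|v\|_{L^p(F)}$ is at most
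$$C\|Dv\|_q\Big(\int_F\int_{\gamma F}|x-y|^{-2n}\Big)^{1/p}\le C\|Dv\|_q\,(e^{\ell/2}r_\gamma)^{n/p}.$$
By (5.2) these contributions add up to $o(1)\|Dv\|_q$. Finally, $\|Dv\|_*\le C\|Dv\|_q$ by (a). ∎

## 6. Solutions of small energy

We treat two situations at once. Either $M_j=M_{\ell_j}$ with $\ell_j\to\infty$, or $M_j=S^n$, in which case $\Theta=\beta$ and $r=0$.

Let $D_j=D+Q_j$ be symmetric first order operators on $M_j$ with $\|Q_jv\|_q\le o(1)\|Dv\|_q$ for all $v$. Let $J_j$ be the functional $J$ formed with $D_j$. The argument below follows the usual scheme for critical equations, as in [8].

**Proposition 6.1.** *Let $\varphi_j$ be small solutions of $D_j\varphi_j=f(\varphi_j)$. After passing to a subsequence, there are bubbles $\beta_j$, with centres $b_j$ and series $\Theta_j$, such that $\|\varphi_j-\Theta_j\|_p\to0$ and*
$$J_j(\Theta_j)\le\tfrac14\omega_n+Ce_j^2,\qquad e_j:=\|D_j\Theta_j-f(\Theta_j)\|_q+r(b_j)^{n/2}.$$

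**Proof.** *Step 1: convergence to a bubble.* Lemma 5.3(b) gives
$$\|\varphi_j\|_p\le C\|D\varphi_j\|_q\le C\|\varphi_j\|_p^{p-1}.$$
Thus $\|\varphi_j\|_p\ge c$, and the same lemma then gives $\|D\varphi_j\|_*\ge c$.

The proposition is invariant under conjugating all data by elements of $\mathcal G$. So we may assume $\|D\varphi_j\|_{L^1(S^n,g_o)}\ge c$. We work in $g_o$ and write $F_j$ for the domain $F_o$ of the conjugated group.

The Green operator of $S^n$ is compact on $L^1$. Lemma 5.3(a) therefore gives the following.

$(*)$ If $\|v_j\|_p+\|Dv_j\|_q$ is bounded, then a subsequence converges in $L^1(S^n)$ to some $v\in H_1^q(S^n)$. Moreover $1_{F_j}v_j\to v$ weakly in $L^p$ and strongly in $L^s$ for $s<p$, and $1_{F_j}Dv_j\to Dv$ weakly in $L^q$.

The limit $\beta$ of $\varphi_j$ solves (2.1) and has $\|\beta\|_p^p\le\omega_n$. It is non-zero because $\int_{F_j}|\varphi_j|^{p-1}\ge c$. By Theorem 3.1 it is a bubble. No norm is lost in the limit, so $1_{F_j}\varphi_j\to\beta$ in $L^p$.

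*Step 2: choice of $\beta_j$.* Let $\beta_j$ minimize
$$\beta'\mapsto\int_{S^n}\big(|\beta'|^2-2\operatorname{Re}\langle\varphi_j,\beta'\rangle\big)$$
over a compact neighbourhood of $\beta$ in $\mathcal B$. Then $\beta_j\to\beta$, and for large $j$
$$\int_{S^n}\operatorname{Re}\langle\varphi_j-\beta_j,\xi\rangle=0\qquad\text{for all }\xi\in T_{\beta_j}\mathcal B. \tag{6.1}$$
The metrics $g_{b_j}$ are uniformly equivalent to $g_o$. By Proposition 5.2, $1_{F_j}\Theta_j\to\beta$ weakly in $L^p$ and the norms converge, so the convergence is strong. Hence $v_j=\varphi_j-\Theta_j$ satisfies $\|v_j\|_p\to0$.

*Step 3: $\|v_j\|_p\le Ce_j$.* We have
$$\|D_jv_j-A_jv_j\|_q\le e_j,\qquad A_j=\int_0^1f'(\Theta_j+sv_j)\,ds, \tag{6.2}$$
and $1_{F_j}A_j\to f'(\beta)$ in $L^n$. Note that $\frac1q=\frac1n+\frac1p$.

Suppose that $e_j/\|v_j\|_p\to0$ along a subsequence. Then $z_j=v_j/\|v_j\|_p$ satisfies $Dz_j=A_jz_j+o(1)$ in $L^q$. Its limit $z$ in the sense of $(*)$ solves $Dz=f'(\beta)z$. By (6.1) and the bound $\|\Theta_j-\beta_j\|_{L^1}\le Ce_j$, it is orthogonal to $T_\beta\mathcal B$. So $z=0$ by Lemma 3.2. It follows that
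$$\|Dz_j\|_q\le\|A_j-f'(\beta)\|_{L^n(F_j)}+C\|z_j\|_{L^q(F_j)}+o(1)\to0 .$$
Since $\|z_j\|_p=1$, this contradicts Lemma 5.3(b).

*Step 4: the energy.* By (6.2) we also have $\|D_jv_j\|_q\le Ce_j$. As $\varphi_j$ is a critical point of $J_j$,
$$J_j(\Theta_j)=J_j(\varphi_j)+\tfrac12(D_jv_j,v_j)+O(\|v_j\|_p^2)\le\tfrac14\omega_n+Ce_j^2.\qquad∎$$

## 7. Proof of the main theorem

### 7.1. Part (A)

Suppose that $M_{\ell_j}$ carries a small solution for some sequence $\ell_j\to\infty$. Propositions 5.2 and 6.1, with $Q_j=0$, give
$$c\,e^{\ell_j/2}\,r(b_j)^n\le C\,r(b_j)^n,$$
which is impossible for large $j$. So Lemma 2.1 applies to $M_\ell$ for all large $\ell$. For $k=1$, $M_\ell$ is conformal to $S^{n-1}\times\mathbb R/\ell\mathbb Z$, and the negative trace means antiperiodicity. ∎

### 7.2. Part (B)

The tensor $h$ is invariant under $O(3)\times O(n-2)$. With $|y|=\sin s$ we have
$$g_{\rm can}+th=ds^2+u^2g_{S^2}+v^2g_{S^{n-3}},\qquad u^2=\sin^2s+t\sin^4s,\quad v=\cos s .$$
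Take orthonormal vectors $e_1,e_2$ tangent to $S^2$ and $e_3,e_4$ tangent to $S^{n-3}$. The combination of sectional curvatures
$$K_{12}+K_{34}-K_{13}-K_{24}=u^{-2}+v^{-2}-(u'/u-v'/v)^2$$
depends only on the Weyl tensor. Its $t$-derivative at $t=0$ is $-3$ for all $s\in(0,\pi/2)$. By continuity, the linearized Weyl tensor $\dot W$ of $h$ vanishes nowhere.

The stabilizer of any point contains reflections in $n-1$ orthogonal tangent directions. The invariant $4$-form $\sum\dot W_{ij}\wedge\dot W_{ij}$ therefore vanishes. By (1.2), if $\delta$ is small, all metrics in (B) satisfy
$$\mathcal W(\Phi)\ge ct^2\qquad\text{for all unit spinors at all points.} \tag{7.1}$$
In particular their Weyl tensor has no zero.

By Lemma 2.1 it remains to exclude small solutions $\varphi_j$ for a sequence $g_j=g_{\rm can}+t_jh_j$ with $t_j\to0$ and $h_j\to h$ in $C^3$. Represent $[g_j]$ by $B=e^{H_j}$ as in Section 4. Then $\|H_j\|_{C^1}=O(t_j)$, so Proposition 6.1 applies. It gives bubbles $\beta_j$ with centres $b_j$ such that $\|\varphi_j-\beta_j\|_p\to0$ and
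$$(Q_j\beta_j,\beta_j)\le C\|Q_j\beta_j\|_q^2. \tag{7.2}$$
After passing to a subsequence, one of two cases occurs. In each we pull back $g_j$ and $\varphi_j$ by diffeomorphisms that are $O(t_j)$-close to the identity, apply Proposition 6.1 again, and contradict (7.2) for the new data.

*Case 1: $b_j\to b\in\mathbb H^{n+1}$.* Use $g_b$ as background metric. We have $H_j/t_j\to\dot H$, the trace-free part of $-\frac12g_{\rm can}^{-1}h$.

Let $H$ be the $L^2(g_b)$-orthogonal projection of $\dot H$ to the trace-free, divergence-free fields. By York's decomposition, $\dot H-H$ is the trace-free part of a Lie derivative of $g_b$. Hence $H\ne0$, because $\dot W\neq0$. Pulling back by the corresponding flow, we achieve $H_j/t_j\to H$ in $C^1$.

The measures $|\varphi_j|^pd\mathrm{vol}$ still converge weakly to $d\mathrm{vol}_{g_b}$. So the new bubbles subconverge to a Killing spinor $\beta$ of $g_b$. Since $\sum e_i\cdot\nabla_{He_i}\beta=\frac12(\operatorname{tr}H)\beta=0$ and $\operatorname{div}H=0$, we get $\|Q_j\beta_j\|_q=o(t_j)$. By (4.2),
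$$t_j^{-2}(Q_j\beta_j,\beta_j)\to\tfrac14\int|H|^2+\int\langle Z_2(H)\beta,\beta\rangle .$$

The point $b$ is fixed by $n-1$ reflections in $O(3)\times O(n-2)$ with mutually orthogonal mirrors, and these preserve $H$. In a suitable stereographic chart, $b=(0,1)$ and the reflections are $x_i\mapsto-x_i$ for $2\le i\le n$. By (4.3), the last integral is $\langle\Xi\,\Phi,\Phi\rangle$ for some $\Xi\in\Lambda^3\mathbb R^n\oplus\Lambda^4\mathbb R^n$ that is invariant under these reflections. Thus $\Xi=0$. The limit is positive, contradicting (7.2).

*Case 2: $b_j$ leaves every compact set.* Choose rotated stereographic charts in which $g_{\rm can}=g_o$ and $b_j=(0,\varepsilon_j)$ with $\varepsilon_j\to0$. Pull back by the diffeomorphisms of Section 4, so that (4.4) holds on the unit ball $U$ with $t=t_j$.

After rescaling by $\varepsilon_j$, these diffeomorphisms converge locally uniformly to the identity. The rescaled measures $|\varphi_j|^pd\mathrm{vol}$ therefore still converge weakly to $d\mathrm{vol}_{g_o}$. Hence the new centres $(a_j,\varepsilon_j')$ satisfy $a_j/\varepsilon_j\to0$ and $\varepsilon_j'/\varepsilon_j\to1$.

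Outside $U$ the bubble is $O(\varepsilon_j^{(n-1)/2})$ in $C^1(g_o)$. This region contributes $O(t_j\varepsilon_j^{(n-1)/2})$ to $\|Q_j\beta_j\|_q$. By (4.2) it contributes $O(t_j^2\varepsilon_j^{n-1})$ to $(Q_j\beta_j,\beta_j)$. As $n\ge6$, Lemma 4.2 and (7.1) give
$$(Q_j\beta_j,\beta_j)\ge ct_j^2\varepsilon_j^4,\qquad\|Q_j\beta_j\|_q^2=o(t_j^2\varepsilon_j^4).$$
This again contradicts (7.2). ∎

### 7.3. Part (C)

Take an adapted chart $U$ at the given point. Choose it so small that no non-zero harmonic spinor vanishes identically outside $\overline U$. Let $\eta\in C_c^\infty(U,[0,1])$ equal $1$ near $0$, and let $b=(0,\varepsilon)$ and $\beta=\beta_{b,\Phi}$. Write $D_0$ for the Euclidean Dirac operator, and $G:L^q\to L^p$ for the Green operator of $D$ on $M$.

We have $\|D_0\beta\|_1=O(\varepsilon^{(n-1)/2})$. So there is a spinor $\xi=O(\varepsilon^{(n-1)/2})$, supported outside $U$, such that $\psi=\eta D_0\beta-\xi$ is orthogonal to $\ker D$. We take $\xi=0$ if $\ker D=0$. Put
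$$E=D(\eta\beta)-\psi=\eta Q\beta+\operatorname{grad}\eta\cdot\beta+\xi,\qquad\chi=\eta\beta-GE .$$
Then $D\chi=\psi$ and $(D\chi,\chi)=(\psi,\eta\beta)-(E,\eta\beta)+(GE,E)$. Hence
$$(D\chi,\chi)=\tfrac n2\omega_n-\int\eta^2\operatorname{Re}\langle Q\beta,\beta\rangle+(GE,E)+O(\varepsilon^n), \tag{7.3}$$
$$\|D\chi\|_q^q\le(\tfrac n2)^q\omega_n+\|\xi\|_q^q. \tag{7.4}$$

Let $n\ge6$. Then $\|\xi\|_q^q=O(\varepsilon^{n(n-1)/(n+1)})=o(\varepsilon^4)$. Lemma 4.2 gives $\|E\|_q=o(\varepsilon^2)$ and
$$(D\chi,\chi)=\tfrac n2\omega_n-c_n\varepsilon^4\mathcal W(\Phi)+o(\varepsilon^4).$$
Thus $\mathcal F(\chi)>1/\Lambda_n$ for small $\varepsilon$, which is (1.1).

Let $n\in\{4,5\}$. Now $(GE,E)$ is no longer negligible, and we cancel it with a second test spinor. Repeat the construction with
$$\beta_-=(2\varepsilon)^{(n-1)/2}|x-b|^{-n}(-\varepsilon-x)\cdot\Phi,$$
which solves $D_0\beta_-=-f(\beta_-)$, and call the results $E_-$ and $\chi_-$. Then (7.4) is unchanged. The first terms on the right of (4.2) and (7.3) change sign, and so does the middle term of (4.3). Hence
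$$\begin{aligned}(D\chi,\chi)-(D\chi_-,\chi_-)={}&n\omega_n-\int\eta^2P_b^n\big(\operatorname{tr}(e^H-1)+2\langle (x\wedge Z)\Phi,\Phi\rangle\big)\\&+(G(E-E_-),E+E_-)+O(\varepsilon^n).\end{aligned}$$
By (4.4) and (4.5),
$$|E|+|E_-|\le C\varepsilon^{\frac{n-1}2}(\varepsilon+|x|)^{3-n},\qquad|E-E_-|\le C\varepsilon^{\frac{n+1}2}(\varepsilon+|x|)^{2-n}.$$
So the term containing $G$ is $O(\varepsilon^4)$ for $n=4$, and $O(\varepsilon^5|\log\varepsilon|)$ for $n=5$. The integral $m_\varepsilon=\int\eta^2P_b^n|x|^4$ is comparable to $\varepsilon^4|\log\varepsilon|$ and to $\varepsilon^4$, respectively. Lemma 4.1 gives
$$(D\chi,\chi)-(D\chi_-,\chi_-)=n\omega_n-\frac{\mathcal W(\Phi)+o(1)}{24n(n+2)}\,m_\varepsilon>n\omega_n$$
for small $\varepsilon$. Thus $\mathcal F(\chi)$ or $-\mathcal F(\chi_-)$ exceeds $1/\Lambda_n$. As $n\not\equiv3\bmod4$, the spinor bundle has a real-linear isometry that anticommutes with $D$. So (1.1) follows in both cases.

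The existence of a minimizer now follows from Ammann's theorem. ∎

## 8. Application to the spinorial $\tau$-invariant

We prove Theorem 1.2 by adding rapid oscillations to the metric one at a time, in the manner of Nash's corrugations. Each oscillation leaves the Dirac operator unchanged in the limit, but raises the denominator of $\mathcal F$. To record this gain, define for continuous $\rho\ge1$
$$\mu(g,\rho)=\sup_{D\varphi\neq0}\frac{(D\varphi,\varphi)}{\|\rho D\varphi\|_q^2}.$$
Let $\chi:M\to[0,1]$ be smooth and compactly supported in a chart diffeomorphic to $\mathbb R^n$. For $0<\delta<1$ put
$$\rho_\chi=\Big(\frac1{2\pi}\int_0^{2\pi}(1+\delta\chi\cos\theta)^{1/(n-1)}d\theta\Big)^{-1/p}.$$
This function does not depend on the metric. Since $n\ge3$, strict concavity gives $\rho_\chi\ge1$, with strict inequality where $\chi>0$.

**Lemma 8.1.** *There are $\delta_n,C_n>0$, depending only on $n$, with the following property. If $\delta<\delta_n$ and $g\in\mathcal R$, then there are $g_j\in\mathcal R$ with*
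$$\limsup_{j\to\infty}\mu(g_j,\rho)\le\max\{\mu(g,\rho\rho_\chi),\ \Lambda_n^{-1}+C_n\delta\}.$$

**Proof.** *Step 1: the metrics.* Let $\nu$ be the unit normal of the level sets of the coordinate $x_1$. Extend $\nu/\nu(x_1)$ from a neighbourhood of $\operatorname{supp}\chi$ to a bounded field $X$ on $\mathbb R^n$ with $X(x_1)=1$. Its flow yields a function $s$ with $ds\ne0$ and $\nu(s)=0$ near $\operatorname{supp}\chi$. Put
$$a_j=\delta\chi\cos(js),\qquad B=1+a_j\,\nu\otimes\nu,\qquad g_j=g^B .$$
Take a frame with $e_1=\nu$. The derivatives of $a_j$ do not enter $Z$, and the remaining terms of $Z$ are multiples of $\sum_{i,l>1}\langle\nabla_{e_i}\nu,e_l\rangle\,\nu\wedge e_i\wedge e_l$. This vanishes because the second fundamental form is symmetric.

Since $\nu(s)=0$, the operator (4.1) is therefore
$$D_j=D+\cos(js)L,$$
where $L$ is a fixed operator with principal part $\delta\chi\,\nu\cdot\nabla_\nu$. With all integrals taken with respect to $g$,
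$$\mu(g_j,\rho)=\sup\frac{(D_j\varphi,\varphi)}{\|\rho_jD_j\varphi\|_q^2},\qquad\rho_j=\rho\,(1+a_j)^{-1/(2n)}.$$
Moreover $\rho_j^{-p}\to(\rho\rho_\chi)^{-p}$ weakly-$*$ in $L^\infty$.

*Step 2: the Green operators.* If $\delta_n$ is small, the estimate (T1) holds for $D_j$ uniformly in $j$, with a leading constant depending only on $n$. For smooth $\xi$ we have $D_j\xi\to D\xi$ weakly-$*$ in $L^\infty$. By symmetry of $D_j$, if $\varphi_j\to\varphi$ in $L^1$ and $D_j\varphi_j\rightharpoonup\psi$, then $D\varphi=\psi$.

In particular, orthonormal bases of $\ker D_j$ subconverge in $L^p$ to orthonormal systems in $\ker D$. As $g\in\mathcal R$, the kernels have equal dimension for large $j$. So $g_j\in\mathcal R$, and the projections onto the kernels converge as operators $L^q\to L^p$.

The Green operators $G_j$ of $D_j$, extended by $0$ on the kernels, are uniformly bounded from $L^m$ to $H_1^m$ for $m\in\{q,2\}$. Otherwise (T1) would produce a non-zero limit that lies in $\ker D$ and is orthogonal to it. It follows that $\psi_j\rightharpoonup\psi$ in $L^q$ implies $G_j\psi_j\rightharpoonup G\psi$ in $H_1^q$.

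*Step 3: splitting.* Choose $\psi_j\perp\ker D_j$ with $\|\rho_j\psi_j\|_q=1$ and $(G_j\psi_j,\psi_j)\ge\mu(g_j,\rho)-1/j$. Pass to a subsequence that realizes the upper limit and along which $\psi_j\rightharpoonup\psi$. Then $\psi\perp\ker D$. Split $\psi_j=\psi_j'+\psi_j''$ as in (T4), so that $\psi_j''\rightharpoonup0$.

Up to uniformly small errors in $L^q$, the $\psi_j'$ are bounded in $L^2$. Since $H_1^2\subset L^p$ is compact, $G_j\psi_j'\to G\psi$ in $L^p$. Thus
$$(G_j\psi_j,\psi_j)=(G\psi,\psi)+(G_j\psi_j'',\psi_j'')+o(1).$$
Passing to the limit in $(\psi_j',\xi)\le\|\rho_j\psi_j'\|_q\|\xi/\rho_j\|_p$ gives $\|\rho\rho_\chi\psi\|_q\le\liminf\|\rho_j\psi_j'\|_q$. So the first term is at most $\mu(g,\rho\rho_\chi)\|\rho_j\psi_j'\|_q^2+o(1)$.

The spinors $\varphi_j=G_j\psi_j''$ tend weakly to $0$ in $H_1^q$. By (T1),
$$\|D\varphi_j-\psi_j''\|_q\le C\delta\|\psi_j''\|_q+o(1),\qquad\|\varphi_j\|_p\le C\|\psi_j''\|_q+o(1),$$
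where $C$ depends only on $n$. By (T2) and the bound $\rho_j\ge(1+\delta)^{-1/(2n)}$, the second term is at most $(\Lambda_n^{-1}+C_n\delta)\|\rho_j\psi_j''\|_q^2+o(1)$.

Finally $\|\rho_j\psi_j'\|_q^2+\|\rho_j\psi_j''\|_q^2\le1$, because the supports are disjoint and $q<2$. ∎

**Proof of Theorem 1.2.** Fix $g\in\mathcal R$ and $\delta<\delta_n$. Choose finitely many functions $\chi$ whose positivity sets cover $M$. Repeating them often enough, we obtain a finite product $\rho=\prod\rho_{\chi_i}$ with arbitrarily large minimum. So we can arrange
$$\mu(g,\rho)<\Lambda_n^{-1}+2C_n\delta.$$
By Lemma 8.1 we can remove one factor of $\rho$ and keep this inequality, at the cost of changing the metric within $\mathcal R$. After finitely many steps we reach $g'\in\mathcal R$ with $\mu(g',1)<\Lambda_n^{-1}+2C_n\delta$. Now use (2.2) and let $\delta\to0$. ∎

## Appendix. Analytical tools

**(T1)** On a closed spin manifold, for $m\in\{q,2\}$,
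$$\|\nabla\varphi\|_m\le C\|D\varphi\|_m+C_g\|\varphi\|_m,\qquad\|\varphi\|_p\le C\|\nabla\varphi\|_q+C_g\|\varphi\|_q,$$
where $C$ depends only on $n$. This follows from the Euclidean Calderón–Zygmund and Sobolev inequalities, using cut-off functions with $\sum\zeta_i^m=1$ supported in small normal charts.

**(T2)** If $\varphi_j\rightharpoonup0$ in $H_1^q$, then $(D\varphi_j,\varphi_j)\le\Lambda_n^{-1}\|D\varphi_j\|_q^2+o(1)$.

Indeed, $\mathcal F\le\Lambda_n^{-1}$ for compactly supported spinors on $\mathbb R^n$, by conformal invariance. So for any $\epsilon>0$ we have $\mathcal F\le\Lambda_n^{-1}+\epsilon$ for spinors supported in sufficiently small balls of $M$. Take cut-off functions supported in such balls with $\sum\zeta_i^2=1$. Then
$$(D\varphi_j,\varphi_j)=\sum_i(D(\zeta_i\varphi_j),\zeta_i\varphi_j)\le(\Lambda_n^{-1}+\epsilon)\sum_i\|\zeta_iD\varphi_j\|_q^2+o(1).$$
The last sum is at most $\|D\varphi_j\|_q^2$, by the reverse Minkowski inequality in $L^{q/2}$.

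**(T3)** (Adams [1].) Let $\psi\in L^q(S^n)$, and suppose $\int_{B_\varrho}|\psi|\le K\varrho^{(n-1)/2}$ for all balls. Then $I\psi(x)=\int|x-y|^{1-n}|\psi(y)|\,dy$ satisfies
$$\|I\psi\|_p\le CK^{\frac2{n+1}}\|\psi\|_q^{\frac{n-1}{n+1}}.$$
Following Hedberg [11], one minimizes the bound $I\psi\le C(\varrho\,\mathcal M\psi+K\varrho^{-(n-1)/2})$ over $\varrho$ and applies the maximal theorem to $\mathcal M\psi$.

**(T4)** (Subsequence splitting, [2, §5.2].) A bounded sequence in $L^q$ has a subsequence of the form $\psi_j'+\psi_j''$, where the two summands have disjoint supports, the functions $|\psi_j'|^q$ are equi-integrable, and $\operatorname{vol}\{\psi_j''\ne0\}\to0$.

## References

1. D. R. Adams, *A note on Riesz potentials*, Duke Math. J. 42 (1975).
2. F. Albiac, N. Kalton, *Topics in Banach Space Theory*, Springer, 2006.
3. B. Ammann, *A spin-conformal lower bound of the first positive Dirac eigenvalue*, Diff. Geom. Appl. 18 (2003).
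4. B. Ammann, *The smallest Dirac eigenvalue in a spin-conformal class and cmc-immersions*, Comm. Anal. Geom. 17 (2009); arXiv:math/0309061.
5. B. Ammann, M. Dahl, E. Humbert, *Surgery and the spinorial τ-invariant*, Comm. Partial Differential Equations 34 (2009).
6. B. Ammann, J.-F. Grosjean, E. Humbert, B. Morel, *A spinorial analogue of Aubin's inequality*, Math. Z. 260 (2008).
7. B. Ammann, E. Humbert, B. Morel, *Mass endomorphism and spinorial Yamabe type problems on conformally flat manifolds*, Comm. Anal. Geom. 14 (2006).
8. A. Bahri, J.-M. Coron, *On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain*, Comm. Pure Appl. Math. 41 (1988).
9. W. Borrelli, A. Malchiodi, R. Wu, *Ground state Dirac bubbles and Killing spinors*, Comm. Math. Phys. 383 (2021).
10. J.-P. Bourguignon, P. Gauduchon, *Spineurs, opérateurs de Dirac et variations de métriques*, Comm. Math. Phys. 144 (1992).
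11. L. I. Hedberg, *On certain convolution inequalities*, Proc. Amer. Math. Soc. 36 (1972).
12. T. Isobe, *A perturbation method for spinorial Yamabe type equations on $S^m$ and its application*, Math. Ann. 355 (2013).
13. T. Isobe, T. Xu, *Solutions of spinorial Yamabe-type problems on $S^m$: perturbations and applications*, arXiv:2304.02807.
14. J. Lott, *Eigenvalue bounds for the Dirac operator*, Pacific J. Math. 125 (1986).
15. A. Maalaoui, Y. Sire, T. Xu, *Constructions of Delaunay-type solutions for the spinorial Yamabe equation on spheres*, arXiv:2301.03757.
16. P. Martynyuk, *Conformally critical metrics and optimal bounds for Dirac eigenvalues on spin surfaces*, arXiv:2604.14840.
17. Y. Sire, T. Xu, *On the Bär-Hijazi-Lott invariant for the Dirac operator and a spinorial proof of the Yamabe problem*, arXiv:2112.03640.
18. J. Wei, T. Xu, *Noncompactness and a sharp dimension threshold for the spinorial Yamabe equation*, arXiv:2611.38828.
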